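\documentclass[a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\isom}{Isom}

\begin{document}
\title{Weighted volumes at infinity and applications to classical Schottky groups of $\HH^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapovich asked whether a finitely generated Kleinian group of critical exponent less than $1$ has to be of classical Schottky type. We show that it does not: each number in $(\frac12,1)$ is the Hausdorff dimension of the limit set of a non-classical Schottky group of rank two in $PSL_2(\CC)$. Then we weight the Patterson--Sullivan measure by the null Minkowskian coordinates of a closed geodesic and compare it with a tube. This shows that, in every dimension and every rank, a free convex cocompact group of critical exponent at most $\frac1{10}$ is a classical Schottky group. For groups generated by elements of small translation length, the comparison gives the exact threshold, which is $\frac12$.
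\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma<\isom(\HH^n)$, $n\geq3$, is a \emph{classical Schottky group} if there are generators $\gamma_1,\dots,\gamma_k$ and disjoint closed round balls $D_1^\pm,\dots,D_k^\pm$ of the sphere at infinity $S_\infty$ such that $\gamma_i$ maps the exterior of $D_i^-$ onto the interior of $D_i^+$. Any set of generators may be used. When $n=3$ and Jordan domains are allowed in place of round discs, one obtains all Schottky groups. Marden \cite{Marden} proved that some of them are not classical, and Yamamoto \cite{Yamamoto} wrote one down. This paper is about how far the size of the limit set $\Lambda$ decides the matter. We measure it by the critical exponent
\[
\delta=\inf\Big\{s>0:\ \sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma x)}<\infty\Big\},
\]
which for a convex cocompact group is the Hausdorff dimension of $\Lambda$ \cite{Sullivan}.

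By the work of Phillips--Sarnak \cite{PS} and Doyle \cite{Doyle}, the exponent of a classical Schottky group stays away from $n-1$. In the converse direction, Kapovich \cite[Problem 1.6]{Kap09} (see also \cite[Conjecture 10.14]{Kap07}) asked whether a finitely generated Kleinian group with $\delta<1$ is geometrically finite, and whether it is of classical Schottky type. Liu and Wang \cite{LW23,LW26} answered the first question positively. We answer the second one negatively.

\begin{theorem}[Non-classical groups]\label{thm:non}
For any $t\in(\frac12,1)$ and $\epsilon>0$, there is a Schottky group $\Gamma<PSL_2(\CC)$ with $\delta=t$ which is generated by two elements of translation length less than $\epsilon$ and is not classical. It is not classical as a subgroup of $\isom(\HH^n)$ either, for any $n\geq3$.
\end{theorem}

The groups are explicit. They are $\langle\alpha,\iota\alpha\iota\rangle$, where
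\begin{equation}\label{eq:example}
\alpha(z)=e^{\frac1{N^2}+\frac{2\pi i}N}z,\qquad \iota(z)=1+\frac{\rho^2}{z-1},\qquad \frac{100}{N^2}\leq\rho\leq\frac1{10N}
\end{equation}
and $N\geq1000$ is an integer. Theorem \ref{thm:non} contradicts the main theorem of \cite{Hou23}, which states that Schottky groups of $PSL_2(\CC)$ with $\delta<1$ are classical. We do not examine the argument of that paper. Our proof, in Section \ref{sec:non}, is elementary and can be read on its own.

The question does have a positive answer once $1$ is replaced by a smaller number.

\begin{theorem}[Small exponent]\label{thm:small}
A free convex cocompact subgroup of $\isom(\HH^n)$ with $\delta\leq\frac1{10}$ is a classical Schottky group.
\end{theorem}

\begin{theorem}[Short generators]\label{thm:short}
For any $s<\frac12$ there is $\epsilon(s)>0$, independent of the dimension and of the rank, with the following property. A free convex cocompact subgroup of $\isom(\HH^n)$ that has $\delta\leq s$ and is generated by elements of translation length at most $\epsilon(s)$ is a classical Schottky group.
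\end{theorem}

It is proved in \cite{LW26} that a finitely generated, torsion-free, discrete group with $\delta<1$ is free and geometrically finite. Since a parabolic element forces $\delta\geq\frac12$, the words ``free convex cocompact'' can be replaced in both theorems by ``finitely generated, torsion-free, discrete''.

The existence of some positive threshold is due to Hou, who proved it in $\HH^3$ \cite{Hou10,Hou13} and has recently treated higher dimensions \cite{Hou26}. We are not aware of an earlier numerical value. Theorems \ref{thm:non} and \ref{thm:short} show that, for groups with short generators, the threshold is exactly $\frac12$. For general groups we only prove that it lies in $[\frac1{10},\frac12]$, in every dimension $n\geq3$.

Our use of coordinates as weights comes from Nguyen's weighted monotonicity theorems \cite{Nguyen}. He uses the Minkowskian coordinates of $\HH^n$, whose Hessian is proportional to the metric, to weight the volume of a minimal submanifold and to define round and flat metrics on $S_\infty$. The submanifold is compared with a tube under one natural weight, and a comparison lemma carries the estimate over to other weights. Our argument has two similar steps, with the Patterson--Sullivan measure in place of the submanifold. A hyperplane orthogonal to a closed geodesic cuts $\Lambda$ in two, and we measure each half in the flat metric of the opposite endpoint. A hyperplane that minimises the sum is called a \emph{neck}. The Comparison Lemma \ref{lem:comparison} says that the measure is at least as far from a neck as it would be for a tube. When $\delta<\frac12$, it follows that two necks can only meet if they are close to each other (Proposition \ref{prop:meet}). The round balls of Theorems \ref{thm:small} and \ref{thm:short} are bounded by necks.

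\begin{remark}
Groups of Schottky type may have parabolic factors. The groups \eqref{eq:example} have none, and we use the word classical in its usual sense, recalled above. Theorem \ref{thm:non} still holds if the balls $D_i^\pm$ are allowed to be tangent. It says nothing about the looser notion in which each cyclic factor may have a fundamental polyhedron with many faces.
\end{remark}

\section{Minkowskian coordinates and volumes at infinity}

Let $\langle v,w\rangle=v_0w_0-\sum_{i\geq1}v_iw_i$. We write $\HH^n=\{\langle x,x\rangle=1,\ x_0>0\}$ and $S_\infty=\{\langle b,b\rangle=0,\ b_0=1\}$. A vector $v$ defines a \emph{Minkowskian coordinate} $\xi_v=\langle v,\cdot\rangle$ on both sets, and $\hess\xi_v=\xi_v\,g$ on $\HH^n$. Along a unit speed geodesic $c$ this reads $\xi_v''=\xi_v$, so
\[
c(t)=\tfrac12\left(e^{-t}p+e^{t}q\right),\qquad \langle p,q\rangle=2,
\]
where $p,q$ are null vectors representing the endpoints. The level sets of
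\[
\tau:=\tfrac12\log(\xi_p/\xi_q)
\]
are the hyperplanes orthogonal to $c$, together with their ideal boundaries. One has $\tau(c(t))=t$ and
\begin{equation}\label{eq:time}
\xi_{c(t)}=\sqrt{\xi_p\xi_q}\,\cosh(\tau-t).
\end{equation}

Take a half-space model in which a point $y\in S_\infty$ is at infinity. Let the null vector $p$ represent $P\in\RR^{n-1}$, and let $z\in\HH^n$ be at height $t$ above $O\in\RR^{n-1}$. Then for $b\in\RR^{n-1}$,
\begin{equation}\label{eq:half}
\frac{\xi_p}{\xi_y}(b)=\kappa\,\langle p,y\rangle\,|b-P|^2,\qquad
\frac{\xi_z}{\xi_y}(b)=\kappa\,\langle z,y\rangle\left(|b-O|^2+t^2\right),
\end{equation}
where $\kappa>0$ only depends on the scale of the model.

Until Section \ref{sec:non}, $\Gamma$ is a free convex cocompact group of rank $k\geq2$. (Theorems \ref{thm:small} and \ref{thm:short} are obvious for cyclic groups.) Then $\delta>0$, and the quotient has finitely many closed geodesics below any given length. By \cite{Sullivan}, there is a finite measure $\mu$ on $\Lambda$, the Patterson--Sullivan measure, with the two following properties.
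\begin{enumerate}
\item For future vectors $v$ of time or null type, the measures $\mu_v:=\xi_v^{-\delta}\mu$ satisfy $\gamma_*\mu_v=\mu_{\gamma v}$ for all $\gamma\in\Gamma$.
\item A ball of radius $\eta\leq1$ centred on $\Lambda$ has measure comparable to $\eta^\delta$. In particular, $\mu$ has no atom.
\end{enumerate}
The measure $\mu_v$ plays the role of the $\delta$-dimensional volume under the metric $\xi_v^{-2}g_{S_\infty}$, which is round for a time coordinate and flat for a null coordinate. When $\mu_v$ is finite, we denote by $\hat\mu_v$ the proportional probability measure.

\begin{definition}
A \emph{wall system} is a union of finitely many $\Gamma$-orbits of hyperplanes whose closures in $\HH^n\cup S_\infty$ are disjoint from each other and from $\Lambda$. Its \emph{chambers} are the components of its complement in $\HH^n$.
\end{definition}

The closure of a wall is a compact subset of $(\HH^n\cup S_\infty)\setminus\Lambda$, where $\Gamma$ acts properly. So a wall system is locally finite and its walls have trivial stabilisers. The chambers and the walls are the vertices and the edges of a tree, on which $\Gamma$ acts with finite quotient. By \cite{Serre}, $\Gamma$ is the free product of the fundamental group of the quotient graph and of the chamber stabilisers, one for each orbit.

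\begin{lemma}\label{lem:walls}
If $\Gamma$ has a wall system whose chambers have trivial stabilisers, then it is classical.
\end{lemma}
\begin{proof}
The action on the tree is free. Lift a maximal subtree of the quotient graph. There are $2k$ edges leaving the lift, and they are paired by a free basis of $\Gamma$. The half-spaces behind the corresponding walls have disjoint closures, and their ideal boundaries are the balls $D_i^\pm$.
\end{proof}

\section{Necks and Comparison Lemma}

Let $c$ be the axis of an element $\alpha\in\Gamma$ of translation length $\ell$, oriented so that $\alpha p=e^{-\ell}p$ and $\alpha q=e^\ell q$. The measure $\nu:=(\xi_p\xi_q)^{-\delta/2}\mu$ is invariant by $\alpha$, and $\tau\circ\alpha=\tau+\ell$.

\begin{definition}
The \emph{naturally weighted volume} of $\Lambda$ along $c$ is
\[
A(t):=\int\max\left(e^{-t}\xi_p,\ e^t\xi_q\right)^{-\delta}d\mu=\int e^{-\delta|\tau-t|}\,d\nu .
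\]
It is positive, continuous and $\ell$-periodic. If $A$ attains its minimum at $t_0$, we call the hyperplane $H=\{\tau=t_0\}$ a \emph{neck}, with \emph{axis} $c$ and \emph{centre} $x=c(t_0)$.
\end{definition}

Every axis has a neck, and $\Gamma$ maps necks to necks. We will always parametrise $c$ so that $t_0=0$, and we put
\[
r:=e^{-|\tau|},\qquad \sigma_\pm:=\frac2{A(0)}\,r^\delta\,\nu\big|_{\{\pm\tau>0\}}.
\]
The model case, which we call the \emph{tube}, is when $\tau_*\nu$ is the Lebesgue measure. There $A$ is constant and the law of $r$ under $\sigma_\pm$ is $\delta r^{\delta-1}dr$ on $(0,1)$.

\begin{lemma}[Comparison]\label{lem:comparison}
At a neck, $\mu\{\tau=0\}=0$ and $\sigma_\pm$ are probability measures. For any convex, non-increasing function $\varphi:(1,\infty)\to[0,\infty)$,
\begin{equation}\label{eq:comparison}
\int\varphi(r^{-2\delta})\,d\sigma_\pm\leq\int_0^1\varphi(r^{-2\delta})\,\delta r^{\delta-1}dr .
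\end{equation}
\end{lemma}
\begin{proof}
Let $m_+,m_0,m_-$ be the masses of $\{\tau>0\},\{\tau=0\},\{\tau<0\}$ under $r^\delta\nu$. The right and left derivatives of $A$ at $0$ are $\delta(m_+-m_--m_0)$ and $\delta(m_+-m_-+m_0)$. The former is non-negative and the latter is non-positive, so $m_0=0$ and $m_\pm=A(0)/2$.

Write $Z=r^{-2\delta}$, and $u=e^{2\delta t}$ for $t\geq0$. Splitting the integral according to the sign of $\tau$, we have
\[
2\leq\frac{2A(\pm t)}{A(0)}=\frac1{\sqrt u}\left(1+\int\min(Z,u)\,d\sigma_\pm\right),
\]
or equivalently
\begin{equation}\label{eq:hinge}
\int(u-Z)_+\,d\sigma_\pm\leq(\sqrt u-1)^2\qquad\text{for all }u\geq1.
\end{equation}
For the tube, this is an equality. It remains to write $\varphi(Z)=\varphi(\infty)+\int_{(1,\infty)}(u-Z)_+\,\varphi''(du)$ and to integrate \eqref{eq:hinge} against the positive measure $\varphi''$.
\end{proof}

\begin{corollary}\label{cor:weights}
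At a neck, for any $a,\beta\in(0,1)$ and $t>0$,
\begin{gather}
\sigma_\pm\{r<a\}\geq a^{2\delta},\qquad \sigma_\pm\{|\tau|\leq t\}\leq2\delta t,\label{eq:slab}\\
\int(1-r)^{-\beta}d\sigma_\pm\leq1+\frac{\pi^2}6\cdot\frac{\delta\beta}{1-\beta}.\label{eq:moment}
\end{gather}
If $\delta<1$, the closure of a neck is disjoint from $\Lambda$.
\end{corollary}
\begin{proof}
Let $v=a^{-2\delta}$. By \eqref{eq:hinge} with $u=v^2$, one has $(v^2-v)\,\sigma_\pm\{Z\leq v\}\leq(v-1)^2$. This gives the first half of \eqref{eq:slab}, and the second half follows by choosing $a=e^{-t}$.

The weight $(1-r)^{-\beta}$ is a power series in $r=Z^{-1/(2\delta)}$ with positive coefficients, so it is convex and decreasing in $Z$. By \eqref{eq:comparison} and $r^\delta\leq1$, its integral is at most
\[
1+\delta\int_0^1\frac{(1-r)^{-\beta}-1}r\,dr=1+\delta\sum_{j\geq1}\left(\frac1{j-\beta}-\frac1j\right)\leq1+\frac{\delta\beta}{1-\beta}\sum_{j\geq1}\frac1{j^2}.
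\]

Finally, near the sphere $\{\tau=0\}$ the function $\tau$ is Lipschitz and $\sigma_++\sigma_-$ is comparable to $\mu$. By \eqref{eq:slab}, a ball of radius $\eta$ centred on this sphere has $\mu$-measure $O(\eta)$. When $\delta<1$, its centre cannot belong to $\Lambda$.
\end{proof}

We now look at a neck $H$ from one of its own ideal points $y$. In a half-space model with $y$ at infinity, the endpoints of the axis are two points $P,Q\in\RR^{n-1}$ and $H$ is their vertical bisector. Let $h=|P-Q|$ and let $O$ be their midpoint. The centre of the neck is at height $h/2$ above $O$.

\begin{proposition}[Two balls]\label{prop:balls}
Suppose that $\delta\leq s<\frac12$. Then $\mu_y$ is finite, and each of the open balls $B(P,h/4)$, $B(Q,h/4)$ has $\hat\mu_y$-measure at least
\[
\theta(s):=\frac{6^{-2s}}2\left(1+\frac{\pi^2s^2}{3(1-2s)}\right)^{-1}.
\]
Moreover, there is $R=R(s)$ such that
\begin{equation}\label{eq:tail}
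\hat\mu_y\{|b-O|>Rh\}<\theta(s)<\tfrac12 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\omega(b)=h^{-1}\max(|b-P|,|b-Q|)$. Because $\langle p,y\rangle=\langle q,y\rangle$, it follows from \eqref{eq:half} that $\mu_y$ is proportional to
\[
m:=\omega^{2\delta}(\sigma_++\sigma_-),
\]
and that $r$ is the ratio of the smaller to the larger of $|b-P|,|b-Q|$. By the triangle inequality,
\[
\frac1{1+r}\leq\omega\leq\frac1{1-r}.
\]
So \eqref{eq:moment} with $\beta=2\delta$ bounds the total mass of $m$ by $2\big(1+\frac{\pi^2\delta^2}{3(1-2\delta)}\big)$. On the set $\{\tau>0,\ r<\frac15\}$, one has $|b-Q|=r\omega h<h/4$ and $\omega\geq\frac56$. By \eqref{eq:slab}, the $m$-measure of this set is at least $(\frac56)^{2\delta}5^{-2\delta}=6^{-2\delta}$. The same holds at $P$. This proves the first claim, since $\theta$ is decreasing.

For the second claim, note that $|b-O|\leq\omega h$ and that the total mass of $m$ is at least $1$, because $\omega\geq\frac12$. Let $\beta=s+\frac12\in(2s,1)$. For $R\geq1$,
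\[
m\{\omega>R\}\leq R^{2s-\beta}\int(1-r)^{-\beta}\,d(\sigma_++\sigma_-).
\]
By \eqref{eq:moment}, this tends to $0$ as $R\to\infty$, at a rate that only depends on $s$.
\end{proof}

\section{Applications to groups of small critical exponent}

\subsection{Necks that meet}

We say that a geodesic \emph{crosses} a hyperplane if its endpoints lie strictly on opposite sides of it.

\begin{proposition}\label{prop:meet}
Let $H,H'$ be two necks, with axes $c,c'$ and centres $x,x'$. Suppose that their closures intersect.
\begin{enumerate}
\item If $\delta\leq s<\frac12$, then $d(x,x')\leq D(s)$ for a constant that only depends on $s$.
\item If $\delta\leq\frac1{10}$, then $d(x,x')<\frac32$, $c$ crosses $H'$ and $c'$ crosses $H$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $n\geq3$, the necks have a common ideal point $y$. Proposition \ref{prop:balls} applies to both of them, with the same measure $\hat\mu_y$. Let $P,Q,O,h$ and $P',Q',O',h'$ be their data. Then
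\begin{equation}\label{eq:dist}
\cosh d(x,x')=\frac{h^2+h'^2+4|O-O'|^2}{2hh'}.
\end{equation}

By \eqref{eq:tail}, the balls $B(P',h'/4)$ and $B(Q',h'/4)$ both meet $\{|b-O|\leq Rh\}$. Therefore $h'\leq4Rh$ and $|O-O'|\leq Rh+h'$. By symmetry $h\leq4Rh'$, and the first part follows from \eqref{eq:dist}.

For the second part, we have $6^{-1/5}>0.698$ and $1+\frac{\pi^2}{240}<1.042$, so
\[
\theta\left(\tfrac1{10}\right)>\frac{0.698}{2.084}>\frac13 .
\]
Hence no three of the four balls are pairwise disjoint. The two balls of one neck are disjoint, so each ball meets a ball of the other neck. After exchanging $P'$ and $Q'$ if necessary, this gives
\[
|P-P'|<\frac{h+h'}4,\qquad|Q-Q'|<\frac{h+h'}4 .
\]
We can suppose that $h\geq h'$. Both distances are then less than $h/2$, and so $|P'-Q|$ and $|P-Q'|$ are greater than $h/2$. Thus the bisector of $P,Q$ separates $P'$ from $Q'$, and the bisector of $P',Q'$ separates $P$ from $Q$. We also have $h<h'+\frac{h+h'}2$, that is $h<3h'$, and $|O-O'|<\frac{h+h'}4$. Now \eqref{eq:dist} gives
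\[
\cosh d(x,x')<\frac58\left(\frac h{h'}+\frac{h'}h\right)+\frac14<\frac73<\cosh\frac32 .\qedhere
\]
\end{proof}

\subsection{Cutting along necks}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We build a wall system made of necks, one orbit at a time, starting from the empty system. Suppose that some chamber of the current system has a non-trivial stabiliser. Among the non-trivial elements that stabilise a chamber, choose $\alpha$ with the least translation length. Let $W$ be a chamber that it stabilises and $c$ be its axis. The endpoints of $c$ are limits of an $\alpha$-orbit in $W$, and they lie on no wall. So $c$ is contained in $W$ and crosses no wall.

Let $H$ be a neck of $c$, with centre $x$. Its closure $\overline H$ is disjoint from $\Lambda$ by Corollary \ref{cor:weights}, and from the closures of the walls by Proposition \ref{prop:meet}. We claim that $\overline H\cap\gamma\overline H=\emptyset$ for all $\gamma\neq1$.

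Suppose not. The set $\overline H\cup\gamma\overline H$ is connected and avoids the closures of the walls, so $\gamma W=W$. By Proposition \ref{prop:meet}, $d(x,\gamma x)<\frac32$. The choice of $\alpha$ then gives $d(x,\alpha x)<\frac32$. Since $\Gamma$ is free, the subgroup $\langle\alpha,\gamma\rangle$ is either cyclic or free with basis $\alpha,\gamma$. In the second case at least $3^j$ elements move $x$ by less than $\frac32j$, for every $j\geq1$, and so $\delta\geq\frac23\log3>\frac1{10}$. In the first case $\gamma$ translates along $c$. Then $H$ and $\gamma H$ are distinct hyperplanes orthogonal to $c$, and their closures are disjoint. This proves the claim, and the orbit of $H$ can be added to the system.

It remains to see that the process stops. The translates of $H$ that lie in $W$ form a single orbit under the stabiliser $G$ of $W$. They split $G$ as $G_1*G_2$ or as $G_1*\ZZ$, where the $G_i$ are the stabilisers of the new chambers. Because $c$ crosses $H$, the element $\alpha$ stabilises no new chamber. So when $G=G_1*G_2$, both factors are non-trivial. In either case, the sum of
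\[
\max\left(2\operatorname{rank}(\operatorname{Stab}W')-1,\ 0\right)
\]
over the orbits of chambers $W'$ strictly decreases. After at most $2k-1$ steps all stabilisers are trivial, and Lemma \ref{lem:walls} applies.
\end{proof}

\subsection{Groups with short generators}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Let $\epsilon\leq\frac1{10}$. We call an axis \emph{short} if the generator of its stabiliser has translation length at most $\epsilon$.

Distinct short axes are far from each other. Indeed, suppose that they are at distance $L$ and let $\alpha,\alpha'$ generate their stabilisers. The elements $\alpha^j\alpha'$, $1\leq j\leq1/\epsilon$, freely generate a semigroup, and they all move a suitable point of the first axis by at most $2L+2$. Therefore
\begin{equation}\label{eq:far}
\frac12>\delta\geq\frac{\log\lfloor1/\epsilon\rfloor}{2L+2}.
\end{equation}

Let $c_1,\dots,c_l$ represent the $\Gamma$-orbits of short axes and let $\alpha_i$ generate the stabiliser of $c_i$. By hypothesis the $\alpha_i$ generate the abelianisation of $\Gamma$, so $l\geq k$. Choose a neck $H_i$ of each $c_i$. When $\epsilon$ is small in terms of $s$, it follows from \eqref{eq:far}, Proposition \ref{prop:meet} and Corollary \ref{cor:weights} that their translates form a wall system, in which walls with distinct axes are distinct.

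We claim that a wall $H$, with axis $c$ and centre $x$, crosses no short axis $c'\neq c$. Suppose that it does, at a point $z$. By \eqref{eq:far}, the distance $d=d(x,z)$ is as large as we wish. The walls with axis $c'$ are spaced by at most $\epsilon$ and their closures avoid $\overline H$. So for one of them, whose data we denote by $\tau',\sigma'_\pm$, we have $|\tau'|\leq\epsilon$ on $\overline H$. By \eqref{eq:time}, the density of $\mu_z$ with respect to $\sigma'_++\sigma'_-$ varies by a factor of at most $2^\delta e^{2\delta\epsilon}\leq2$. Hence $\hat\mu_z\leq\sigma'_++\sigma'_-$, and by \eqref{eq:slab},
\begin{equation}\label{eq:equator}
\hat\mu_z\left\{|\tau'|\leq\tfrac15\right\}\leq\tfrac25 .
\end{equation}
Now apply Proposition \ref{prop:balls} to $H$, with $y$ the endpoint of the ray from $x$ through $z$. The point $z$ is at height $e^dh/2$ above $O$. By \eqref{eq:half}, the density of $\mu_z$ with respect to $\mu_y$ decreases with $|b-O|$. So the ball $B=\{|b-O|\leq Rh\}$ satisfies $\hat\mu_z(B)\geq\hat\mu_y(B)>\frac12$. Seen from $z\in c'$, this ball has angular radius at most $4Re^{-d}$. Its centre $O$ is an ideal point of $H$, so $|\tau'(O)|$ and $|\tau'(z)|$ are at most $\frac1{10}$. When $d$ is large in terms of $s$, $B$ is thus contained in $\{|\tau'|\leq\frac15\}$. This contradicts \eqref{eq:equator} and proves the claim.

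The only walls crossed by $c_i$ are therefore the $\alpha_i^jH_i$, and $\alpha_i$ maps one of the two chambers adjacent to $H_i$ to the other. So the quotient graph has one vertex and $l$ loops, and $\Gamma$ is the free product of a chamber stabiliser and a free group of rank $l$. Since $l\geq k$, the stabiliser is trivial and Lemma \ref{lem:walls} applies.
\end{proof}

\section{Non-classical Schottky groups of dimension less than one}\label{sec:non}

Let $\alpha,\iota,N,\rho$ be as in \eqref{eq:example}. We write
\[
\ell=N^{-2},\qquad\lambda=e^{\ell+2\pi i/N},\qquad D=\{|z-1|\leq\rho\},\qquad\tilde\alpha=\iota\alpha\iota,\qquad\Gamma=\langle\alpha,\tilde\alpha\rangle.
\]
Both generators have translation length $\ell$. The involution $\iota$ exchanges the interior and the exterior of $D$. The multiplier $\lambda$ is of the kind used by J\o rgensen \cite{Jorgensen} to make cyclic groups converge to a rank two cusp: its powers spread evenly over the cylinder $\CC^*$, as in the tube. The idea is that $\alpha$ has a fundamental domain of width about $1/N$ around $D$, whilst all its \emph{round} fundamental annuli have width $O(1/N^2)$ there.

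For $j\neq0$ we have
\begin{equation}\label{eq:sep}
|\lambda^j-1|\geq\frac1{2N}\geq5\rho .
\end{equation}
Indeed, if $N$ divides $j$ then $|\lambda^j-1|\geq1-e^{-1/N}$, and otherwise $|\lambda^j-1|\geq\sin\frac{2\pi}N$.

\begin{lemma}\label{lem:schottky}
The group $\Gamma$ is a Schottky group of rank two. It has index two in $\langle\alpha,\iota\rangle=\langle\alpha\rangle*\langle\iota\rangle$, and $\partial D$ lies in its domain of discontinuity.
\end{lemma}
\begin{proof}
For $j<0$, the disc $\alpha^jD$ has centre $\lambda^j$ and radius less than $\rho$, so it is disjoint from $D$ by \eqref{eq:sep}. Hence the discs $\alpha^jD$, $j\in\ZZ$, are pairwise disjoint. They only accumulate at $0$ and $\infty$. It follows that the $\alpha^j$, $j\neq0$, map $D$ into a compact subset of the interior of $\iota D$, and that the $\tilde\alpha^j$, $j\neq0$, map $\iota D$ into a compact subset of the interior of $D$. By Klein's combination theorem, the two groups are discrete, they are the stated free products, and $\partial D$ avoids the limit set. An element of $\Gamma$ that is not conjugate to a power of a generator is conjugate to a word $\alpha^{j_1}\tilde\alpha^{j_2}\cdots\tilde\alpha^{j_{2m}}$ with non-zero exponents. Such a word maps $\iota D$ into its own interior, so it is loxodromic. Finally, a finitely generated, free, purely loxodromic Kleinian group with non-empty domain of discontinuity is a Schottky group \cite{Maskit}.
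\end{proof}

\begin{lemma}[Thin annuli]\label{lem:thin}
Let $\Delta$ be a closed round disc of the Riemann sphere with $\Delta\subset\alpha\Delta$. Then the $\alpha^j\Delta$, $j\in\ZZ$, are increasing Euclidean discs, with union $\CC$ and intersection $\{0\}$, and $0$ is interior to them. Any point $z\in\alpha^{j+1}\Delta\setminus\alpha^j\Delta$ is at distance at most $8\ell|z|$ from the circle $\alpha^{j+1}\partial\Delta$.
\end{lemma}
\begin{proof}
The disc $\Delta$ is not a half-plane because $\alpha$ rotates by $2\pi/N$, and it is not the exterior of a circle because $|\lambda|>1$. So $\Delta=\{|z-a|\leq R\}$, and the inclusion means
\[
|\lambda-1|\,|a|\leq(e^\ell-1)R\leq2\ell R .
\]
Since $|\lambda-1|\geq2\sin\frac\pi N\geq\frac4N$, this gives $|a|\leq R/2$ and the first statement. For the second one we can suppose that $j=0$. The disc $\alpha\Delta$ is contained in $\{|z-a|\leq(1+4\ell)R\}$. So the ray that starts at $z$ and points away from $a$ meets $\alpha\partial\Delta$ within distance $4\ell R$. It remains to note that $|z|\geq R-|a|\geq R/2$.
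\end{proof}

\begin{proposition}\label{prop:non}
The group $\Gamma$ is not classical.
\end{proposition}
\begin{proof}
Suppose that it is, for some generators and some round discs $D_i^\pm$ with disjoint interiors. Let $\mathcal C$ be the family of all $\Gamma$-translates of the circles $\partial D_i^\pm$. No two circles of $\mathcal C$ cross. A non-empty cyclically reduced word in the generators maps one of the $D_i^\pm$ into itself, and every non-trivial element is conjugate to such a word. Applying this to $\alpha^{-1}$ and $\tilde\alpha^{-1}$, we find discs $\Delta,\tilde\Delta$, bounded by circles of $\mathcal C$, such that
\[
\Delta\subset\alpha\Delta,\qquad\tilde\Delta\subset\tilde\alpha\tilde\Delta .
\]

Lemma \ref{lem:thin} applies to $\iota\tilde\Delta$. Let $j$ be the least integer such that $D\subset\alpha^{j+1}\iota\tilde\Delta$ and let $K$ be the boundary of this disc. Some point of $D$ lies outside $\alpha^j\iota\tilde\Delta$, so the distance from $1$ to $K$ is between $\rho$ and $\rho+16\ell\leq2\rho$. Because $K$ surrounds $0$, it also has a point at distance at least $1$ from $1$. The circle
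\[
\iota K=\tilde\alpha^{j+1}\partial\tilde\Delta\in\mathcal C
\]
is therefore contained in $D$. It has a point at distance at least $\rho/2$ from $1$ and a point at distance at most $\rho^2$ from $1$. So its radius is at least $\frac12(\frac\rho2-\rho^2)\geq\frac\rho5\geq20\ell$.

Now apply Lemma \ref{lem:thin} to $\Delta$. One of the circles $\alpha^m\partial\Delta\in\mathcal C$ passes within $16\ell$ of the centre of $\iota K$, and so has a point strictly inside $\iota K$. It also has a point outside $D$, since it surrounds $0$. These two circles of $\mathcal C$ cross, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:dim}
For any $s\in(0,1)$, there is a constant $C_s>0$, independent of $N$ and $\rho$, such that $\delta\leq s$ when $N^2\rho^{2s}\leq C_s^{-1}$ and $\delta\geq s$ when $N^2\rho^{2s}\geq C_s$.
\end{proposition}
\begin{proof}
The exponent of $\Gamma$ is that of $\langle\alpha,\iota\rangle$. The point $z_0=1+\rho$ lies in the domain of discontinuity, so the spherical derivative $\|\gamma'(z_0)\|$ is comparable to $e^{-d(x,\gamma x)}$, for a fixed $x\in\HH^3$. Thus $\delta$ is the exponent of convergence of $\sum_\gamma\|\gamma'(z_0)\|^s$.

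For $j\neq0$, the map $f_j=\iota\alpha^j$ sends $D$ into itself. Each element of $\langle\alpha,\iota\rangle$ can be written in a unique way as $\alpha^{j_0}f_{j_1}\cdots f_{j_m}$ or as $\alpha^{j_0}f_{j_1}\cdots f_{j_m}\iota$, with $j_0\in\ZZ$ and $m\geq0$. The last factor $\iota$ fixes $z_0$ with derivative $-1$. The spherical derivative of $\alpha^{j_0}$ on $D$ is comparable to $e^{-\ell|j_0|}$, whose $s$-th power is summable. So the series converges if and only if
\begin{equation}\label{eq:series}
\sum_{m\geq0}\ \sum_{j_1,\dots,j_m\neq0}\left|(f_{j_1}\cdots f_{j_m})'(z_0)\right|^s<\infty .
\end{equation}
On the cylinder $\CC/2\pi i\ZZ$, put
\[
w(\zeta)=\frac1{2\cosh(\operatorname{Re}\zeta)-2\cos(\operatorname{Im}\zeta)},\qquad\zeta_j=\frac j{N^2}+\frac{2\pi ij}N .
\]
We have $|f_j'(z)|=\rho^2|\lambda|^{-j}|z-\lambda^{-j}|^{-2}$, which equals $\rho^2w(\zeta_j)$ at $z=1$. By \eqref{eq:sep},
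\[
\tfrac12\rho^2w(\zeta_j)\leq|f_j'|\leq2\rho^2w(\zeta_j)\qquad\text{on }D.
\]
Let $S=\sum_{j\neq0}w(\zeta_j)^s$. By the chain rule, \eqref{eq:series} holds when $2\rho^{2s}S<1$ and fails when $\frac12\rho^{2s}S\geq1$. It remains to see that $S$ is comparable to $N^2$.

For $1\leq j\leq N^2$ one has $w(\zeta_j)\geq\frac16$, so $S\geq N^2/6$. For the upper bound, note that the points $\zeta_j$, $j\in\ZZ$, are at mutual distance at least $1/N$ in the cylinder. The discs of radius $1/(2N)$ around them have disjoint interiors. The function $w$ is comparable to $|\zeta|^{-2}$ near $0$ and to $e^{-|\operatorname{Re}\zeta|}$ away from $0$. So on the disc around $\zeta_j$, $j\neq0$, it is at least an absolute constant times $w(\zeta_j)$. Hence, for an absolute constant $C$,
\[
S\leq CN^2\int_{\CC/2\pi i\ZZ}w^s,
\]
and the integral is finite because $0<s<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
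For $u\in(\frac12,1)$, the value $\rho=N^{-1/u}$ satisfies \eqref{eq:example} when $N$ is large. Since $N^2\rho^{2s}=N^{2-2s/u}$, Proposition \ref{prop:dim} shows that the corresponding exponents tend to $u$ as $N\to\infty$. Apply this to one value of $u$ on each side of $t$, and fix a large $N$ with $N^{-2}<\epsilon$. The dimension of the limit set is continuous on Schottky space \cite{AR}, so some intermediate value of $\rho$ gives $\delta=t$. By Lemma \ref{lem:schottky} and Proposition \ref{prop:non}, this group is a non-classical Schottky group.

Finally, suppose that $\Gamma$ is classical in $\isom(\HH^n)$. Each ball $D_i^\pm$ has limit points both in its interior and in its exterior, and these lie on the invariant $2$-sphere. So the balls cut this sphere along disjoint round discs, paired by the same generators. This contradicts Proposition \ref{prop:non}.
\end{proof}

\end{document}
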